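\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\sff}{\mathrm{I\!I}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\hRic}{\widehat{\operatorname{Ric}}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\p}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stable Minimal Hypersurfaces in 4- and 5-Manifolds]{Sharp Rigidity of Free Boundary Stable Minimal Hypersurfaces in 4- and 5-Manifolds}
\author{Claude}
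\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove rigidity of complete two-sided stable free boundary minimal hypersurfaces $M^n$, $n=3,4$, in manifolds with nonnegative $(n-1)$-intermediate Ricci curvature and weakly convex, possibly empty, boundary. We assume that the scalar curvature, or the squared mean curvature of the boundary, is at least a nonincreasing function $\kappa(r)>0$ with $\int^\infty r^{3-n}\kappa(r)\,dr=\infty$. No bounded geometry is needed.

Examples show that the integral condition and the range of dimensions are optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,\p M)\hookrightarrow(X^{n+1},\p X)$ be a free boundary minimal immersion with a global unit normal $\eta$. Write $\sff$ and $A$ for the second fundamental forms of $M$ and $\p X$. The immersion is stable if every compactly supported Lipschitz function $\phi$ satisfies
\begin{equation}\label{stab}
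\int_M\big(|\sff|^2+\Ric_X(\eta,\eta)\big)\phi^2+\int_{\p M}A(\eta,\eta)\phi^2\le\int_M|\nabla\phi|^2 .
\end{equation}
Suppose $\Ric_X\ge0$ and $A\geq 0$. If $M$ is compact, or more generally parabolic, then \eqref{stab} forces $\sff$, $\Ric_X(\eta,\eta)$ and $A(\eta,\eta)$ to vanish, and we call $M$ \emph{rigid}. The problem is to decide which ambient conditions make every complete stable $M$ rigid.

Chodosh--Li--Stryker \cite{CLS} proved rigidity in $4$-manifolds without boundary that have $\Ric_2\ge0$, uniformly positive scalar curvature and weakly bounded geometry. Wu \cite{Wu23} extended this to weakly convex boundary, and in \cite{Wu25} replaced the positivity of scalar curvature by uniform mean convexity of $\p X$. Hong--Wang \cite{HWang} recently removed bounded geometry for $4$-manifolds without boundary, with nonnegative sectional curvature and uniformly positive scalar curvature.

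In higher dimensions, the results we know of require stronger positivity. Catino--Mastrolia--Roncoroni \cite{CMR} assume uniformly positive Ricci or bi-Ricci curvature, for $n\le5$. Hong--Yan \cite{HY} treat $5$-manifolds with bounded geometry and uniformly positive $k$-triRicci curvature. Hong--Wu \cite{HWu} treat the Euclidean balls $\mathbb B^5$ and $\mathbb B^6$.

We determine exactly in which dimensions, and for which rates of decay, positive scalar curvature gives rigidity. Below, $r$ is the distance to a fixed point of $X$, $R_X$ is the scalar curvature, and $H_{\p X}=\tr A$. The condition $\Ric_{n-1}\ge0$ is weaker than nonnegative sectional curvature and is recalled in Section \ref{setup}.

\begin{theorem}\label{main}
Let $n\in\{3,4\}$, and let $(X^{n+1},\p X)$ be complete, with $\Ric_{n-1}\ge0$ and weakly convex, possibly empty, boundary. Let $\kappa:[0,\infty)\to(0,\infty)$ be nonincreasing with
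\begin{equation}\label{div}
\int_1^\infty t^{3-n}\kappa(t)\,dt=\infty .
\end{equation}
Assume one of the following:
\begin{itemize}
\item[(a)] $R_X\ge\kappa(r)$ on $X$;
\item[(b)] $\p X\ne\emptyset$ and $H_{\p X}\ge\sqrt{\kappa(r)}$ on $\p X$.
\end{itemize}
Then every complete two-sided stable free boundary minimal immersion $(M^n,\p M)\hookrightarrow(X,\p X)$ is parabolic and totally geodesic, with $\Ric_X(\eta,\eta)=0$ on $M$ and $A(\eta,\eta)=0$ on $\p M$.
\end{theorem}

For $n=3$ and constant $\kappa$, this is the main theorem of \cite{Wu23} without bounded geometry, and it contains the rigidity theorem of \cite{HWang}. In a $4$-manifold the scalar curvature may now decay like $1/(r\log r)$, and in a $5$-manifold like $1/\log r$. The case $n=4$ appears to be new even for closed $X$.

\begin{corollary}
Under the assumptions of Theorem \ref{main}, no such $M$ exists if $\Ric_X>0$, and none with $\p M\neq\emptyset$ exists if $A>0$.
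\end{corollary}

The second statement applies, for example, to the solid paraboloid in $\R^4$ and to every smooth bounded domain in $\R^5$ with $A>0$.

Condition \eqref{div} is unchanged when $\kappa$ is multiplied by a constant, and it never holds for $n\ge5$. So the next result shows that Theorem \ref{main} is optimal in both $n$ and $\kappa$.

\begin{theorem}\label{sharp}
Let $n\ge3$, and let $\kappa>0$ be nonincreasing with $\int_1^\infty t^{3-n}\kappa(t)\,dt<\infty$. For some $c>0$, there are complete manifolds $X^{n+1}$ of nonnegative sectional curvature of each of the following kinds.
\begin{itemize}
\item[(a)] $\p X=\emptyset$, $R_X\ge c\,\kappa(r)$, and $X$ contains a complete two-sided stable minimal hypersurface that is not totally geodesic.
\item[(b)] $\p X$ is nonempty and weakly convex, $H_{\p X}\ge c\sqrt{\kappa(r)}$, and $X$ contains a complete two-sided stable free boundary minimal hypersurface that is not rigid.
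\end{itemize}
\end{theorem}

The proof of Theorem \ref{main} uses neither $\mu$-bubbles nor an analysis of ends. It rests on a lower bound for the Neumann heat kernel $p_t$ of $M$. For $o\in M$, let
\[
\sigma_o(\rho)=\inf\Big\{\int_M\big(|\nabla f|^2+R_Xf^2\big)+\int_{\p M}H_{\p X}f^2\Big\},
\]
where $f$ ranges over Lipschitz functions supported in the intrinsic ball $B_\rho(o)$ with $\int_M f^2=1$.

\begin{theorem}\label{heat}
There are absolute constants $c,\Lambda>0$ with the following property. Let $n\in\{3,4\}$, let $X^{n+1}$ have $\Ric_{n-1}\ge0$ and weakly convex boundary, and let $M$ be a complete two-sided stable free boundary minimal immersion in $X$. Then for all $o\in M$ and $t>0$,
\[
p_t(o,o)\ge c\,t^{-n/2}\big(1+t\,\sigma_o(\Lambda\sqrt t)\big).
\]
\end{theorem}

The strategy comes from the recent proofs of Gromov's volume growth conjecture for manifolds with $\Ric\ge0$. Ge \cite{Ge} introduced the Fisher metric and the entropy of the heat kernel into that problem; see also Kong--Zhu \cite{KZ} and Koirala \cite{Koi}. Our Lemma \ref{rank} is a form of the Hodge obstruction in Antonelli \cite{Ant} and \cite{KZ}. Decaying scalar curvature bounds in dimension three were studied by Munteanu--Wang \cite{MW}. A stable hypersurface, however, has nonnegative Ricci curvature only in a spectral sense, so volume comparison and the Li--Yau inequality are not available. Two ingredients take their place.

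The first is an $L^6$ estimate for the logarithmic gradient of a positive function (Lemma \ref{bochner}). It combines the Bochner formula with stability, an idea of Schoen--Yau \cite{SY} that was developed for Green functions by Cabr\'e--Catino--Mari--Mastrolia--Roncoroni \cite{CCMMR}.

The second is a self-improvement of this estimate by a logarithmic factor (Lemma \ref{improve}). It shows that Brownian motion at time $2T$ retains only a bounded amount of information about its position at time $T$. This serves as our Harnack inequality.

Section \ref{setup} contains preliminaries and an outline.

\section{Set Up}\label{setup}

Manifolds are smooth and connected, and complete means complete as a metric space, boundary included. We write $\nu$ for the outward unit normal of $\p M$ in $M$. The free boundary condition says that $\nu$ is also the outward unit normal of $\p X$. Our sign convention is $A(v,v)=\langle\nabla_v\nu,v\rangle$, and weakly convex means $A\ge0$. Thus $\p M$ is weakly convex in $M$, and $H_{\p X}=H_{\p M}+A(\eta,\eta)$. A \emph{test function} is a compactly supported Lipschitz function on $M$; it need not vanish on $\p M$.

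\begin{definition}
$X^{n+1}$ has $\Ric_{n-1}\ge0$ if $\sum_{j=2}^nK_X(e_1,e_j)\ge0$ for all orthonormal $e_1,\dots,e_n$, where $K_X$ is the sectional curvature.
\end{definition}

By averaging, this implies $\Ric_X\ge0$. Until the end of Section \ref{entropy}, $M$ and $X$ are as in Theorem \ref{heat}, and $C,c$ are positive absolute constants that may change from line to line. Put
\[
q=|\sff|^2+\Ric_X(\eta,\eta)\ge0,\qquad \hRic=\Ric_M+\tfrac34\,q\,g .
\]

\begin{lemma}\label{gauss}
We have $\hRic\ge0$ and $\tr\hRic\ge R_X$.
\end{lemma}

\begin{proof}
As in \cite{CLS}, for a unit vector $e$ the Gauss equation and $\tr\sff=0$ give $\Ric_M(e,e)\ge-|\sff e|^2\ge-\frac{n-1}n|\sff|^2\ge-\frac34q$. They also give $R_M=R_X-2\Ric_X(\eta,\eta)-|\sff|^2\ge R_X-2q$, and $\frac{3n}4\ge2$.
\end{proof}

Let $p_t(x,y)$ be the minimal Neumann heat kernel of $M$. It is smooth, positive and symmetric, and $\int p_t(x,y)\,dy\le1$. It is the transition density of the reflecting Brownian motion $\omega_t$ with generator $\Delta$. We use the following standard fact about complete manifolds with possibly empty boundary.

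\begin{lemma}[{\cite[Theorem 5.1]{Gri99}}]\label{para}
We have $\int_1^\infty p_t(o,o)\,dt=\infty$ if and only if, for every compact set $K$, there are test functions equal to $1$ on $K$ with arbitrarily small Dirichlet energy.
\end{lemma}

In this case $M$ is called \emph{parabolic}. Otherwise the local Poincar\'e and trace inequalities give, for each compact $K$ and all test functions $\phi$,
\begin{equation}\label{nonpara}
\int_K\phi^2+\int_{K\cap\p M}\phi^2\le C_K\int_M|\nabla\phi|^2 .
\end{equation}

Section \ref{secbochner} proves the $L^6$ estimate, and Section \ref{secheat} applies it to $p_t$. Section \ref{secinfo} proves the information bound, and Section \ref{entropy} proves Theorem \ref{heat}. Theorems \ref{main} and \ref{sharp} are proved in Section \ref{final}.

\section{A Weighted Bochner Inequality}\label{secbochner}

For a smooth function $h>0$ with $\p_\nu h=0$, we write throughout
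\begin{gather*}
\xi=\nabla\log h,\qquad w=|\xi|,\qquad z=\Delta h/h,\\
D(h)=w^6+w^2|\nabla\xi|^2+w^2\,\hRic(\xi,\xi)+q\,w^4 .
\end{gather*}

\begin{lemma}\label{bochner}
For $a\in\{0,1\}$ and every test function $\chi\ge0$,
\begin{align}
\int\chi^6h^aD(h)&\le C\int h^a\big(\chi^6|z|^3+\chi^2|\nabla\chi|^4w^2\big),\label{B1}\\
\int\chi^6h^aD(h)&\le C\int h^a\big(\chi^6|z|^3+|\nabla\chi|^6\big).\label{B2}
\end{align}
\end{lemma}

\begin{proof}
By Young's inequality, \eqref{B2} follows from \eqref{B1}. Let $b=a-4$ and $P=\nabla^2h/h=\nabla\xi+\xi\otimes\xi$, so that $\tr P=z$. Consider the vector fields
\[
Y_1=h^aw^2(P\xi-z\xi)=h^b|\nabla h|^2\big(\nabla^2h(\nabla h)-\Delta h\,\nabla h\big),\qquad Y_2=h^aw^4\xi .
\]
The Bochner formula and direct differentiation give
\begin{align*}
h^{-a}\dive Y_1&=w^2\big(|P|^2-z^2+\Ric_M(\xi,\xi)\big)+\langle 2P\xi+bw^2\xi,\;P\xi-z\xi\rangle,\\
h^{-a}\dive Y_2&=4w^2P(\xi,\xi)+(b-1)w^6+w^4z,\\
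\nabla(h^{a/2}w^2)&=h^{a/2}\big(2P\xi+\tfrac b2w^2\xi\big).
\end{align*}
On $\p M$ we have $\langle Y_2,\nu\rangle=0$ and $\langle Y_1,\nu\rangle=-h^aw^2A(\xi,\xi)\le0$.

Put $d\mu=\chi^6h^a\,dV$, and on $\{\chi>0\}$ put $\zeta=|\nabla\chi|/\chi$. Set
\[
\mathcal E=\int\Big[(|z|+\zeta w)(w^2|P|+w^4)+(|z|+\zeta w)^2w^2\Big]d\mu .
\]
Integrate the two divergences against $\chi^6$, and use $\chi^3h^{a/2}w^2$ in \eqref{stab}. This gives
\begin{gather}
\int\big[w^2|P|^2+2|P\xi|^2+bw^2P(\xi,\xi)+w^2\Ric_M(\xi,\xi)\big]d\mu\le C\mathcal E,\label{i1}\\
\Big|\int\big[4w^2P(\xi,\xi)+(b-1)w^6\big]d\mu\Big|\le C\mathcal E,\label{i2}\\
\int\Big[qw^4-4|P\xi|^2-2bw^2P(\xi,\xi)-\frac{b^2}4w^6\Big]d\mu\le C\mathcal E.\label{i3}
\end{gather}
All these integrands vanish where $\xi=0$. Elsewhere let $e=\xi/w$, $\theta=P(e,e)$ and $\Gamma=|P|^2-|Pe|^2$. Add to \eqref{i1} a multiple $k$ of the integral in \eqref{i2} and $\frac34$ times \eqref{i3}:
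\[
\int w^2\big[\hRic(\xi,\xi)+\Gamma+\alpha\theta w^2+\beta w^4\big]d\mu\le C\mathcal E,
\]
where $\alpha=4k-\frac b2$ and $\beta=k(b-1)-\frac3{16}b^2$. We choose
\[
(k,\alpha,\beta)=\big(-\tfrac7{10},-\tfrac45,\tfrac12\big)\ \text{ if }a=0,\qquad
(k,\alpha,\beta)=\big(-\tfrac12,-\tfrac12,\tfrac5{16}\big)\ \text{ if }a=1 .
\]
In both cases $\alpha^2<\frac43\beta$, so the form $\frac13\theta^2+\alpha\theta w^2+\beta w^4$ in $(\theta,w^2)$ is positive definite. Since $n\le4$, we have $\Gamma\ge\frac13(z-\theta)^2$. Also $|P|^2\le2\Gamma+\theta^2$. Hence
\[
\Gamma+\alpha\theta w^2+\beta w^4\ge c(|P|^2+w^4)-Cz^2 .
\]
Using \eqref{i3} once more to bound the term $qw^4$, we get $\int(D(h)+w^2|P|^2)\,d\mu\le C\mathcal E$. Finally, Young's inequality gives, for any $\eps>0$,
\[
\mathcal E\le\eps\int(w^2|P|^2+w^6)\,d\mu+C_\eps\int(|z|^3+\zeta^4w^2)\,d\mu ,
\]
and \eqref{B1} follows.
\end{proof}

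\section{The Neumann Heat Kernel}\label{secheat}

We first fix one variable of the heat kernel.

\begin{lemma}\label{one}
For all $x\in M$ and $t>0$,
\begin{gather}
\int p_t(x,y)\big(|\nabla_y\log p_t|^6+|\p_t\log p_t|^3\big)\,dy\le Ct^{-3},\label{L6}\\
\int p_t(x,y)\,dy=1,\qquad\int d(x,y)\,p_t(x,y)\,dy\le C_0\sqrt t,\label{mass}
\end{gather}
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $h=p_t(x,\cdot)$, so that $z=\p_t\log h$. Both $h$ and $hz$ solve the Neumann heat equation. Hence $(\p_t-\Delta)(hz^2)=-2h|\nabla z|^2$ and $\p_\nu(hz^2)=0$.

Let $0\le\chi\le1$ be Lipschitz with compact support in $M\times(0,\infty)$. Put $d\mu=\chi^6h\,dV\,dt$ and $\zeta^2=|\nabla\chi|^2/\chi^2+|\p_t\chi|/\chi$. Testing the equation for $hz^2$ with $\chi^6$ gives
\[
\int|\nabla z|^2\,d\mu\le C\int z^2(\zeta^2+\zeta w)\,d\mu .
\]
Writing $h|z|^3=z|z|\Delta h$ and integrating by parts gives
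\[
\int|z|^3\,d\mu\le C\int\big(|z|\,w\,|\nabla z|+z^2w\zeta\big)\,d\mu .
\]
By Young's inequality, these two estimates imply
\[
\int|z|^3\,d\mu\le\eps\int(|z|^3+w^6)\,d\mu+C_\eps\int\zeta^6\,d\mu .
\]
By \eqref{B2} with $a=1$, the first term on the right can be absorbed. So
\[
\int|z|^3\,d\mu\le C\iint h\,(|\nabla\chi|^6+|\p_t\chi|^3).
\]
Take $\chi$ to be the product of a spatial cutoff and a time cutoff equal to $1$ on $[t/2,t]$ and supported in $[t/4,2t]$. Letting the spatial cutoff exhaust $M$ and using $\int h\le1$, we get $\int_{t/2}^t\int h|z|^3\le Ct^{-2}$.

The function $t\mapsto\int h|z|^3$ is nonincreasing. Indeed, $h$ and $hz$ both evolve by $e^{s\Delta}$, and H\"older's inequality gives $|e^{s\Delta}(hz)|^3\le(e^{s\Delta}h)^2\,e^{s\Delta}(h|z|^3)$. Thus $\int h|z|^3\le Ct^{-3}$. Now \eqref{B2}, with cutoffs exhausting $M$, gives \eqref{L6}.

In particular $\int|\nabla h|\le Ct^{-1/2}$. For $f=(\rho-d(x,\cdot))_+$ we have $\frac d{dt}\int fh=-\int\langle\nabla f,\nabla h\rangle$, so $\int fh\ge\rho-C_0\sqrt t$. Dividing by $\rho$ and letting $\rho\to\infty$ gives $\int h=1$. Then $\int\min\{d(x,\cdot),\rho\}\,h\le C_0\sqrt t$ for every $\rho$.
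\end{proof}

So $\omega_t$ does not explode. Put $I_t^*(x)=\int p_t(x,y)|\nabla_y\log p_t|^2\,dy$.

\begin{lemma}\label{ito}
Let $\omega_0=x$, $0<t_1<t_2$, and $V=\log p_{t_1}(x,\omega_{t_1})-\log p_{t_2}(x,\omega_{t_2})$. Then
\[
\E|V|\le C\big(1+\log(t_2/t_1)\big),\qquad\E V=\int_{t_1}^{t_2}I_t^*(x)\,dt .
\]
\end{lemma}

\begin{proof}
For $h=p_t(x,\cdot)$ we have $(\p_t+\Delta)\log h=2z-w^2$ and $\p_\nu\log h=0$. By It\^o's formula, $-V$ is $\int_{t_1}^{t_2}(2z-w^2)(\omega_t,t)\,dt$ plus a stochastic integral with quadratic variation $2\int_{t_1}^{t_2}w^2(\omega_t,t)\,dt$. By \eqref{L6}, $\E(|z|+w^2)\le C/t$. Finally $\E z=\int\Delta h=0$, since $\Delta h$ and $\nabla h$ are integrable and $M$ is complete.
\end{proof}

Next we let both variables move. For fixed $y$ and $s$, take $h=p_s(\cdot,y)$, so that $\xi=\nabla_x\log p_s(x,y)$. Define
\[
G_s(x)=\int h\,\xi\otimes\xi\,dy,\qquad I_s=\tr G_s,\qquad\cD_s(x)=\int h\,D(h)\,dy .
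\]
The tensor $G_s$ is the Fisher metric of the heat kernel. By \eqref{mass} and Jensen's inequality, $I_s^3\le\cD_s$.

\begin{lemma}\label{two}
For every test function $\phi\ge0$ and every $s>0$,
\[
\int\phi^6\,\cD_s\le C\int\big(|\nabla\phi|^6+s^{-3}\phi^6\big).
\]
\end{lemma}

\begin{proof}
Apply \eqref{B2} with $a=1$ to $h=p_s(\cdot,y)$ and integrate in $y$. Since $z=\p_s\log p_s(x,y)$, \eqref{L6} gives $\int h|z|^3\,dy\le Cs^{-3}$ for every $x$.
\end{proof}

\section{A Bound on Mutual Information}\label{secinfo}

Lemma \ref{two} shows that the average of $I_T$ against $p_\tau(o,\cdot)$ is at most $C/\tau$ for $\tau\le T$. This just fails to be integrable at $\tau=0$. We gain the missing factor from the case $a=0$ of Lemma \ref{bochner}.

\begin{lemma}\label{improve}
Let $0<\lambda\le\mu$, and let $W\ge0$ be measurable. Suppose that
\begin{equation}\label{hardy}
\int W^3\phi^6\le\int\big(|\nabla\phi|^6+\lambda^3\phi^6\big)
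\end{equation}
for all test functions $\phi\ge0$. Put $L=1+\log(\mu/\lambda)$. Then every smooth $\phi\ge0$ satisfies
\[
\int W\phi^6\le C\mu L^{-4/3}\int\big(\phi^6+\mu^{-3}|\nabla\phi|^6\big).
\]
\end{lemma}

\begin{proof}
By scaling the metric we may assume $\mu=1$. By cutting off and using Fatou's lemma, we may assume that $\phi$ has compact support. For the same reason, \eqref{hardy} holds for all smooth nonnegative functions.

Let $0\le\psi\le1$ be smooth with compact support. Put $\Omega=\{\psi>0\}$ and $S=\int_\Omega(1+|\nabla\psi|^6)$. We claim that
\begin{equation}\label{claim}
\int_{\{\psi=1\}}W\le CL^{-4/3}S .
\end{equation}

\emph{Step 1: an auxiliary function.} Fix $K\ge1$. We construct a smooth $v$ with
\begin{equation}\label{logistic}
(\lambda-\Delta)v=K\psi\,(v+\lambda^2)(1-v),\quad\p_\nu v=0,\quad0\le v\le1,\quad\lambda\int v\le K|\Omega| .
\end{equation}
Start from $v_0=0$ and use the Neumann resolvent to define
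\[
v_{j+1}=(\lambda+2K-\Delta)^{-1}\big(2Kv_j+K\psi\,(v_j+\lambda^2)(1-v_j)\big).
\]
The expression in the large parentheses is a nondecreasing function of $v_j\in[0,1]$ with values in $[0,2K]$. So $0\le v_j\le v_{j+1}\le1$. Moreover $(\lambda+2K)\int v_{j+1}\le2K\int v_j+K|\Omega|$, so $\lambda\int v_j\le K|\Omega|$ by induction. The limit $v$ solves \eqref{logistic} and is smooth by elliptic regularity. It is the resolvent of an $L^2$ function, so $\nabla v\in L^2$.

Let $h=v+\lambda^2$. Then $z=\lambda v/h-K\psi(1-v)$. Since $(v/h)^3\le v/\lambda^2$, we have $\int|z|^3\le CK^3|\Omega|$. Apply \eqref{B1} with $a=0$ and cutoffs exhausting $M$. The cutoff term tends to zero because $\xi\in L^2$, and therefore
\[
\int|\nabla\log h|^6\le CK^3|\Omega| .
\]

\emph{Step 2: the set where $v\ge\frac14$.} Let $u=\log(1+v/\lambda^2)$. Then $\nabla u=\nabla\log h$ and $\lambda^3\int u^6\le C\lambda\int v\le CK|\Omega|$. So \eqref{hardy} gives $\int W^3u^6\le CK^3|\Omega|$. Where $v\ge\frac14$ we have $u\ge cL$. By H\"older's inequality,
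\begin{equation}\label{good}
\int_{\{\psi=1,\ v\ge1/4\}}W\le CKL^{-2}|\Omega| .
\end{equation}

\emph{Step 3: the set where $v<\frac14$.} Let $F=F(v)$ be a smooth nonincreasing function of $v$, equal to $1$ for $v\le\frac14$ and to $0$ for $v\ge\frac12$. Since $\langle\xi,\nabla F\rangle\le0$,
\[
-\int z\,\psi^8F=\int\big(\langle\xi,\nabla(\psi^8F)\rangle-w^2\psi^8F\big)\le16\int F\psi^6|\nabla\psi|^2 .
\]
Where $F\neq0$ we have $-z\ge\frac K2\psi-1$. Hence
\[
\frac K2\int F\psi^9\le\int F\psi^6\big(1+16|\nabla\psi|^2\big)\le C\Big(\int F\psi^9\Big)^{2/3}S^{1/3}.
\]
So the set $\{\psi=1,\ v<\frac14\}$ has volume at most $CK^{-3}S$. By \eqref{hardy}, $\int_{\{\psi=1\}}W^3\le S$. H\"older's inequality now gives
\begin{equation}\label{bad}
\int_{\{\psi=1,\ v<1/4\}}W\le CK^{-2}S .
\end{equation}
Adding \eqref{good} and \eqref{bad} with $K=L^{2/3}$ proves \eqref{claim}.

\emph{Step 4: summation.} Let $\Theta:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Apply \eqref{claim} to $\psi=\Theta(2^{-j}\phi)$ for $j\in\mathbb Z$:
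\[
2^{6j}\int_{\{\phi\ge2^j\}}W\le CL^{-4/3}\Big(2^{6j}\big|\{\phi>2^{j-1}\}\big|+\int_{\{2^{j-1}<\phi<2^j\}}|\nabla\phi|^6\Big).
\]
Summing over $j$ proves the lemma.
\end{proof}

\begin{theorem}\label{info}
If $\omega_0=o$, then for every $T>0$,
\[
\E\log_+\frac{p_T(\omega_T,\omega_{2T})}{p_{2T}(o,\omega_{2T})}\le C .
\]
\end{theorem}

\begin{proof}
Let $0<\tau<T$. By Lemma \ref{two}, $W=cI_{2T-\tau}$ satisfies \eqref{hardy} with $\lambda=1/T$. Apply Lemma \ref{improve} with $\mu=1/\tau$ and $\phi=p_\tau(o,\cdot)^{1/6}$. Using \eqref{L6}, we get
\begin{equation}\label{sum}
\int_0^T\E\,I_{2T-\tau}(\omega_\tau)\,d\tau\le C\int_0^T\frac{d\tau}{\tau\,(1+\log(T/\tau))^{4/3}}\le C .
\end{equation}
Now fix $y$, and put
\[
h(x,\tau)=p_{2T-\tau}(x,y),\qquad h_0=h(o,0),\qquad\Phi=h\log(h/h_0)-h+h_0\ge0 .
\]
Then $(\p_\tau+\Delta)\Phi=hw^2$, $\p_\nu\Phi=0$ and $\Phi(o,0)=0$. Apply It\^o's formula up to the exit time from a large ball, and then Fatou's lemma. This gives
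\[
\E\,\Phi(\omega_T,T)\le\int_0^T\E\,(hw^2)(\omega_\tau,\tau)\,d\tau .
\]
Since $h\log_+(h/h_0)\le\Phi+h$, integrating in $y$ and using \eqref{sum} proves the theorem.
\end{proof}

\section{Entropy and the Loss of Two Dimensions}\label{entropy}

Fix $o\in M$ and $T>0$. Let $\rho_t=p_t(o,\cdot)$, $\Lambda=4C_0$ and $\sigma=\sigma_o(\Lambda\sqrt T)$. Choose a smooth cutoff $0\le\chi\le1$, equal to $1$ on $B_{2C_0\sqrt T}(o)$ and supported in $B_{\Lambda\sqrt T}(o)$, with $|\nabla\chi|\le CT^{-1/2}$. By \eqref{mass}, $Z=\int\chi^6\rho_T\ge\frac12$. We use the probability density
\[
m=Z^{-1}\chi^6\rho_T .
\]
By \eqref{L6}, \eqref{stab} and Lemma \ref{two} with $\phi=m^{1/6}$, for $0<s\le T$ we have
\begin{equation}\label{m}
\int m|\nabla\log m|^6\le\frac C{T^3},\qquad\int mq\le\int|\nabla\sqrt m|^2\le\frac CT,\qquad\int m\,\cD_s\le\frac C{s^3}.
\end{equation}
Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the eigenvalues of $G_s$. We first show that the last two are much smaller than $1/s$ once $\sigma s$ is large.

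\begin{lemma}\label{rank}
For $0<s\le T$ we have $\sigma\int m\lambda_{n-1}^2\le Cs^{-3}$.
\end{lemma}

\begin{proof}
Let $G$ be defined like $G_s$, but with $y$ restricted to a compact set. By monotone convergence, it suffices to prove the estimate for the eigenvalues of $G$, which we also call $\lambda_i$. The tensor $G$ is smooth, and $G\nu=0$ on $\p M$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{G}
|\nabla G|^2+|G|^3+\langle\hRic,G^2\rangle\le C\cD_s .
\end{equation}
For the last term we used $|Gv|^2\le\int hw^2\langle\xi,v\rangle^2\,dy$ and $\hRic\ge0$.

Put $f=\sqrt m\,\lambda_{n-1}$ and $f_1=\sqrt m\,(\lambda_{n-1}-\lambda_n)$. These are test functions, and they agree on $\p M$. On the open set $U=\{\lambda_{n-1}>\lambda_n\}$, let $\pm e$ be the unit eigenvector for $\lambda_n$. It is a smooth line field, with $(\lambda_{n-1}-\lambda_n)|\nabla e|\le|\nabla G|$ on $U$ and $e=\pm\nu$ on $U\cap\p M$. By \eqref{m} and \eqref{G},
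\begin{equation}\label{f}
\int\big(|\nabla f|^2+|\nabla f_1|^2\big)+\int_Uf_1^2|\nabla e|^2\le Cs^{-3}.
\end{equation}
The vector field $Y=(\dive e)e-\nabla_ee$ does not depend on the sign of $e$. It satisfies
\[
\dive Y=(\dive e)^2-\tr(\nabla e\circ\nabla e)-\Ric_M(e,e),\qquad\langle Y,\nu\rangle=H_{\p M}\ \text{ on }U\cap\p M .
\]
Integrate against $(f_1-\eps)_+^2$, which has compact support in $U$, and add $\frac34$ of the stability inequality for $(f_1-\eps)_+$. Letting $\eps\to0$ and using \eqref{f}, we get
\[
\int_Uf_1^2\,\hRic(e,e)+\int_{\p M}H_{\p M}f^2\le Cs^{-3}.
\]
In an eigenbasis of $G$, the inequality $\hRic\ge0$ gives
\[
\lambda_{n-1}^2\tr\hRic\le2\langle\hRic,G^2\rangle+2(\lambda_{n-1}-\lambda_n)^2\,\hRic(e,e),
\]
where the last term is read as zero outside $U$. By Lemma \ref{gauss} and \eqref{G}, it follows that $\int R_Xf^2\le Cs^{-3}$. Stability and \eqref{f} give $\int_{\p M}A(\eta,\eta)f^2\le Cs^{-3}$. Altogether,
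\[
\sigma\int f^2\le\int\big(|\nabla f|^2+R_Xf^2\big)+\int_{\p M}H_{\p X}f^2\le Cs^{-3}.\qedhere
\]
\end{proof}

Let $J(s)=\int mI_s$. By \eqref{m}, $J(s)\le C/s$ for $s\le T$.

\begin{lemma}\label{fisher}
For all sufficiently small $s_1>0$,
\[
\int_{s_1}^TJ(s)\,ds\le\frac n2\log\frac T{s_1}-\log(1+\sigma T)+C .
\]
\end{lemma}

\begin{proof}
For $h=p_s(\cdot,y)$, the Bochner formula and the convexity of $\p M$ give
\[
(\p_s-\Delta)(hw^2)=-2h\big(|\nabla\xi|^2+\Ric_M(\xi,\xi)\big),\qquad\p_\nu(hw^2)\le0 .
\]
Therefore
\begin{equation}\label{dJ}
\frac d{ds}\int mhw^2\,dx+2\int mh|\nabla\xi|^2\,dx\le\int mh\Big(\tfrac32qw^2+|\nabla\log m|\big(w^3+2w|\nabla\xi|\big)\Big)dx .
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{m}, the integral in $y$ of the right side is at most $CT^{-1/2}s^{-3/2}$.

The identity $\int h\,dy=1$ may be differentiated twice in $x$. Indeed, near an interior point $x_0$, the local parabolic Schauder and Harnack estimates bound the derivatives of $h$ by a multiple of $p_{2s}(x_0,y)$. Since $h\nabla\xi=\nabla^2h-h\,\xi\otimes\xi$, we get $\int h\nabla\xi\,dy=-G_s$. Hence $\int h|\nabla\xi|^2\,dy\ge|G_s|^2$.

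Multiply \eqref{dJ} by $s$, integrate over an interval $[s',s'']\subset(0,T]$, and then integrate in $y$. Since $0\le sJ(s)\le C$, this gives
\begin{equation}\label{ode}
\int_{s'}^{s''}\int m\big(2s|G_s|^2-I_s\big)\,ds\le C .
\end{equation}
Now $2s\lambda_i^2\ge2\lambda_i-\frac1{2s}$. Summing over $i\le n$, or only over $i\le n-2$, we obtain
\[
2s|G_s|^2-I_s\ge I_s-\frac n{2s},\qquad2s|G_s|^2-I_s\ge I_s-\frac{n-2}{2s}-4\lambda_{n-1}.
\]
If $\sigma T\le1$, use the first inequality in \eqref{ode} on $[s_1,T]$. If $\sigma T>1$, use the first on $[s_1,1/\sigma]$ and the second on $[1/\sigma,T]$. By Lemma \ref{rank},
\[
\int_{1/\sigma}^T\int m\lambda_{n-1}\,ds\le C\int_{1/\sigma}^\infty\sigma^{-1/2}s^{-3/2}\,ds\le C .
\]
So in the second case $\int_{s_1}^TJ\le\frac n2\log\frac1{\sigma s_1}+\frac{n-2}2\log(\sigma T)+C$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heat}]
Start $\omega$ at $o$, and define the expectation $\tE[\,\cdot\,]=Z^{-1}\E[\chi^6(\omega_T)\,\cdot\,]$. For nonnegative variables $\tE\le2\E$. Under $\tE$, the process $s\mapsto\omega_{T+s}$ is a Brownian motion with initial density $m$. Put
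\[
\ell(s)=\log p_s(\omega_T,\omega_{T+s}),\qquad0<s\le T .
\]

\emph{Step 1: the change of $\ell$.} By Lemma \ref{ito}, $\ell(s)-\ell(T)$ is integrable, with mean $\int_s^T\int mI^*_t\,dt$. The symmetry of $p_t$ gives
\[
\int mI_t^*-J(t)=\iint\big(m(x)-m(y)\big)\,p_t\,|\nabla_y\log p_t|^2\,dx\,dy .
\]
By \eqref{mass}, the spectral theorem and \eqref{m},
\[
\iint p_t\big(\sqrt{m(x)}-\sqrt{m(y)}\big)^2=2\big\langle\sqrt m,(1-e^{t\Delta})\sqrt m\big\rangle\le2t\int|\nabla\sqrt m|^2\le\frac{Ct}T .
\]
Also $\iint(m(x)+m(y))\,p_t|\nabla_y\log p_t|^4\le Ct^{-2}$. Here the term with $m(x)$ is bounded by \eqref{L6}, and the term with $m(y)$ by \eqref{m}. The Cauchy--Schwarz inequality gives $|\int mI_t^*-J(t)|\le C(tT)^{-1/2}$. So for small $s$, Lemma \ref{fisher} yields
\begin{equation}\label{change}
\tE\big[\ell(s)-\ell(T)\big]\le\frac n2\log\frac Ts-\log(1+\sigma T)+C .
\end{equation}

\emph{Step 2: small times.} Since $\chi$ has compact support, for all sufficiently small $s$ we have
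\[
\sup_y\ s^{-n/2}\int\chi^6(x)\,e^{-d(x,y)/\sqrt s}\,dx\le C .
\]
How small $s$ must be depends on $M$, $o$ and $T$, but $C$ does not. Put $d_s=d(\omega_T,\omega_{T+s})/\sqrt s$ and
\[
Q=s^{-n/2}e^{-d_s}\,\frac{\rho_{T+s}(\omega_{T+s})}{\rho_T(\omega_T)\,p_s(\omega_T,\omega_{T+s})}.
\]
Then
\[
\tE Q=Z^{-1}\iint s^{-n/2}e^{-d(x,y)/\sqrt s}\chi^6(x)\rho_{T+s}(y)\,dx\,dy\le C .
\]
Since $\log Q\le Q$,
\[
-\ell(s)-\frac n2\log s\le Q+d_s+\big|\log\rho_T(\omega_T)-\log\rho_{T+s}(\omega_{T+s})\big| .
\]
By \eqref{mass} and Lemma \ref{ito}, the right side has expectation at most $C$. Thus $\ell(s)$ has integrable negative part, and $\tE\,\ell(s)\ge-\frac n2\log s-C$. Together with \eqref{change}, this gives
\[
\tE\,\ell(T)\ge-\frac n2\log T+\log(1+\sigma T)-C .
\]

\emph{Step 3: back to $o$.} By Theorem \ref{info}, the same lower bound holds for $\tE\log\rho_{2T}(\omega_{2T})$, with a larger $C$. Jensen's inequality then gives
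\[
p_{4T}(o,o)=\E\,\rho_{2T}(\omega_{2T})\ge\tfrac12\,\tE\,\rho_{2T}(\omega_{2T})\ge c\,T^{-n/2}(1+\sigma T).
\]
Since $\sigma_o$ is nonincreasing, the theorem follows with $t=4T$.
\end{proof}

\section{Proof of Main Theorem and Necessity of the Decay Assumption}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $o\in M$. There is a constant $r_1$ such that
\[
\sigma_o(\rho)\ge c\,\kappa(2\rho+r_1)\qquad\text{for all }\rho>0 .
\]
In case (a) this is immediate, because $H_{\p X}\ge0$ and the immersion does not increase distances. In case (b) it is Lemma \ref{meanconvex} in the Appendix. By Theorem \ref{heat} and \eqref{div},
\[
\int_1^\infty p_t(o,o)\,dt\ge c\int_1^\infty t^{1-n/2}\kappa\big(2\Lambda\sqrt t+r_1\big)\,dt=\infty .
\]
So $M$ is parabolic. Insert the test functions of Lemma \ref{para} into \eqref{stab}. Each of $|\sff|^2$, $\Ric_X(\eta,\eta)$ and $A(\eta,\eta)$ is nonnegative, so all three vanish.
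\end{proof}

We turn to the examples. As in \cite[Example 1.2]{CLS}, we look for a nonparabolic totally geodesic slice with small potential. The final perturbation in part (a) is the one used in \cite{HWang}. We will use the bound $p_t(o,o)\le C/|B_{\sqrt t}(o)|$, which holds on complete manifolds with $\Ric\ge0$ \cite{LY} and on convex Euclidean domains \cite{Gri91}. It shows that such a space is nonparabolic when $\int_1^\infty\rho\,|B_\rho(o)|^{-1}d\rho<\infty$.

\begin{proof}[Proof of Theorem \ref{sharp}]
In this proof constants may depend on $n$ and $\kappa$. Let
\[
f_0(\rho)=\inf_{s>0}\ \kappa(s)^{-1/2}(1+\rho/s).
\]
This function is positive, concave and nondecreasing, and $f_0\le2\kappa^{-1/2}$. Separating the cases $s\ge\rho$ and $s\le\rho$ gives $f_0(\rho)^{-2}\le\kappa(\rho)+2\rho^{-2}\int_0^\rho s\kappa(s)\,ds$. By Fubini's theorem,
\begin{equation}\label{conv}
\int_1^\infty\rho^{3-n}f_0(\rho)^{-2}\,d\rho<\infty .
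\end{equation}
Choose a smooth concave nondecreasing function $f$ that equals $\sin\rho$ near $0$ and is comparable to $f_0$ on $[1,\infty)$.

Fix also a smooth convex function $\beta$ with $0\le\beta'\le1$, with $\beta=0$ on $(-\infty,-2]$, and with $0<\beta'<1$ on $[-1,0]$. Define the smoothed maximum $u\vee v=u+\beta(v-u)$. It satisfies $\nabla(u\vee v)=(1-\beta')\nabla u+\beta'\nabla v$ and $\nabla^2(u\vee v)\ge(1-\beta')\nabla^2u+\beta'\nabla^2v$.

(a) Let $N=(\R^3,d\rho^2+f(\rho)^2g_{S^2})\times\R^{n-3}$, and let $d$ be the distance to its origin $o$. Then $N$ has nonnegative sectional curvature, $R_N\ge cf_0(d)^{-2}$, and $|B_\rho(o)|\ge c\rho^{n-2}f_0(\rho)^2$ for large $\rho$. By \eqref{conv}, $N$ is nonparabolic. The function $\varphi=\sqrt{1+d^2}$ is smooth, convex and $1$-Lipschitz.

For $\eps>0$, let $X\subset N\times\R^2$ be the graph of the convex function $U(x,t)=\varphi(x)\vee\eps t^2$ on $N\times\R$. By the Gauss equation, $X$ has nonnegative sectional curvature. The curvature is strictly positive near $(o,0)$, where $\nabla^2U>0$. Since $|\nabla_xU|\le1$, each $2$-plane of $N$ lifts to a $2$-plane of $X$ with at least half its curvature. Hence $R_X\ge cR_N$.

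The slice $M=X\cap\{t=0\}$ is totally geodesic by symmetry. Its metric does not depend on $\eps$ and is bi-Lipschitz to that of $N$, so $M$ is nonparabolic. Along $M$ we have $U_t=0$ and $U_{tt}=2\eps\beta'(-\varphi)$. So the Gauss equation gives $\Ric_X(\eta,\eta)=\eps q_0$, where $q_0$ does not depend on $\eps$ and is supported in the compact set $K=\{\varphi\le2\}$. By \eqref{nonpara} we can fix $\eps$ so that $\int_M(\eps q_0+\eps1_K)\phi^2\le\int_M|\nabla\phi|^2$ for all test functions.

Let $\Sigma\not\equiv0$ be a trace-free symmetric $2$-tensor on $M$ supported near $o$, and let $\theta(t)$ be a cutoff equal to $1$ near $0$ with small support. Add $2\delta\,t\,\theta(t)\,\Sigma$ to the metric of $X$. The induced metric of $M$ is unchanged, and its second fundamental form becomes $\pm\delta\Sigma$. So $M$ is minimal but not totally geodesic. For small $\delta$, the sectional curvature stays positive on the support of the perturbation. The potential $q$ changes by $O(\delta)$, and only on $K$, so $M$ stays stable. Finally, if $r$ is the distance from $(o,0)$, then $d\le2r$. Hence $R_X\ge cf_0(2r)^{-2}\ge c\,\kappa(r)$.

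(b) If $n\ge5$, take an example $M'\subset X'$ from part (a) with $\dim M'=n-2$. Then $M'\times\mathbb B^2\subset X'\times\mathbb B^2$ is stable and not totally geodesic, and the ambient boundary has mean curvature $1$.

Let $n\in\{3,4\}$. By \eqref{conv}, $f$ is unbounded. So $f^{-1}$ is smooth, increasing and convex on $[0,\infty)$, with derivative at least $1$. For $(x,y,t)\in\R^{n-3}\times\R^2\times\R$ and $0<\eps\le1$, put
\[
F(y)=f^{-1}\big(\sqrt{1+|y|^2}-1\big),\qquad
U=\big(F+\sqrt{1+|x|^2}\big)\vee\big(\tfrac12F+\sqrt{1+\eps t^2}\big).
\]
Let $X$ be the convex domain $\{x_0\ge U\}\subset\R^{n+1}$. We have $\nabla^2U\ge\frac12\nabla^2F$ and $|\nabla U|\le|\nabla F|+1$. So the curvature of $\p X$ in the angular direction of $y$ is at least
\[
\frac c{\sqrt{1+|y|^2}}=\frac c{1+f(F)}\ge\frac c{f_0(r)}\ge c\sqrt{\kappa(r)},
\]
where we used $F\le x_0\le r+C$ on $\p X$.

The slice $M=X\cap\{t=0\}$ is a flat free boundary minimal hypersurface that does not depend on $\eps$. It is a convex domain with $|B_\rho|\ge c\rho^{n-2}f_0(\rho)^2$ for large $\rho$, so it is nonparabolic. Along $\p M$, the function $A(\eta,\eta)=U_{tt}/\sqrt{1+|\nabla U|^2}$ is $\eps$ times a fixed nonzero function with compact support. By \eqref{nonpara}, $M$ is stable for small $\eps$, and it is not rigid.
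\end{proof}

\section{Appendix}

\begin{lemma}\label{meanconvex}
In case (b) of Theorem \ref{main}, for each $o\in M$ there is $r_1$ such that $\sigma_o(\rho)\ge c\,\kappa(2\rho+r_1)$ for all $\rho>0$.
\end{lemma}

\begin{proof}
We use the standard support function argument, as in \cite{HHWu}. Let $\delta$ be the distance to $\p X$ in $X$. Let $x$ be the image of a point of $B_\rho(o)$, and let $\gamma$ be a shortest unit speed geodesic from $\p X$ to $x$. For a suitable $r_1$ independent of $\rho$, both $x$ and $\gamma(0)$ lie in $\{r\le2\rho+r_1\}$. Put $H_0=\sqrt{\kappa(2\rho+r_1)}$, so that $H_{\p X}(\gamma(0))\ge H_0$. The second variation of length, applied to the fields $(1-t/\delta(x))E(t)$ with $E$ parallel and normal to $\gamma$, gives $\delta(x)\le n/H_0$.

Variations by parallel normal fields give a smooth function $\bar\delta\ge\delta$ near $x$, with $\bar\delta(x)=\delta(x)$, $\nabla\bar\delta(x)=\gamma'$ and $\nabla^2\bar\delta(x)=-\mathcal Q$. Here $\mathcal Q(\gamma',\cdot)=0$, and for a parallel unit normal field $E$,
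\[
\mathcal Q(E,E)=A(E,E)+\int_0^{\delta(x)}K_X(E,\gamma')\,dt .
\]
The $n$ eigenvalues of $\mathcal Q$ on $\gamma'^\perp$ have sum at least $H_0$, and any $n-1$ of them have nonnegative sum. So the form $H_0\,d\bar\delta^2+\mathcal Q$ has trace at least $H_0$ on every hyperplane of $T_xX$.

Let $\psi=e^{-H_0\delta}$. It is supported from below at $x$ by $e^{-H_0\bar\delta}$, whose Hessian at $x$ is $H_0\psi\,(H_0\,d\bar\delta^2+\mathcal Q)$. Since $M$ is minimal, $\Delta_M\psi\ge e^{-n}H_0^2$ on $B_\rho(o)\setminus\p M$ in the barrier sense, and hence as distributions. Also $|\nabla\psi|\le H_0$.

Let $f$ be a test function supported in $B_\rho(o)$. Test the inequality with $f^2\min\{1,d(\cdot,\p M)/\eps\}$ and let $\eps\to0$:
\[
e^{-n}H_0^2\int_Mf^2\le2H_0\int_M|f||\nabla f|+H_0\int_{\p M}f^2 .
\]
Thus $H_0^2\int_Mf^2\le C\int_M|\nabla f|^2+C\int_{\p M}H_{\p X}f^2$. Since $R_X\ge0$, this proves the lemma.
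\end{proof}

\begin{thebibliography}{CCMMR26}

\bibitem[Ant26]{Ant} G. Antonelli, \emph{Universal volume growth bounds from positive intermediate curvature}, arXiv:2608.14507.

\bibitem[CCMMR26]{CCMMR} X. Cabr\'e, G. Catino, L. Mari, P. Mastrolia and A. Roncoroni, \emph{Gradient estimates for the Green kernel under spectral Ricci bounds, and the stable Bernstein theorem in $\R^4$}, arXiv:2604.14393.

\bibitem[CLS24]{CLS} O. Chodosh, C. Li and D. Stryker, \emph{Complete stable minimal hypersurfaces in positively curved 4-manifolds}, J. Eur. Math. Soc. (2024), arXiv:2202.07708.

\bibitem[CMR24]{CMR} G. Catino, P. Mastrolia and A. Roncoroni, \emph{Two rigidity results for stable minimal hypersurfaces}, Geom. Funct. Anal. 34 (2024), 1--18.

\bibitem[Ge26]{Ge} J. Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.

\bibitem[Gri91]{Gri91} A. Grigor'yan, \emph{The heat equation on noncompact Riemannian manifolds}, Mat. Sb. 182 (1991), 55--87.

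\bibitem[Gri99]{Gri99} A. Grigor'yan, \emph{Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds}, Bull. Amer. Math. Soc. 36 (1999), 135--249.

\bibitem[HWa26]{HWang} H. Hong and G. Wang, \emph{Stable minimal hypersurfaces in positively curved 4-manifolds}, arXiv:2608.22261.

\bibitem[HWu26]{HWu} H. Hong and Y. Wu, \emph{Stable free boundary minimal hypersurfaces in $\mathbb B^5$ and $\mathbb B^6$}, arXiv:2608.14037.

\bibitem[HY24]{HY} H. Hong and Z. Yan, \emph{Rigidity and nonexistence of CMC hypersurfaces in 5-manifolds}, arXiv:2405.06867.

\bibitem[Koi26]{Koi} R. Koirala, \emph{Volume growth under positive intermediate curvature and a Ricci lower bound}, arXiv:2608.17977.

\bibitem[KZ26]{KZ} B. Kong and X. Zhu, \emph{Positive scalar curvature and volume growth}, arXiv:2608.14438.

\bibitem[LY86]{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

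\bibitem[MW22]{MW} O. Munteanu and J. Wang, \emph{Geometry of three-dimensional manifolds with scalar curvature lower bound}, arXiv:2201.05595.

\bibitem[SY76]{SY} R. Schoen and S.-T. Yau, \emph{Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature}, Comment. Math. Helv. 51 (1976), 333--341.

\bibitem[Wu79]{HHWu} H. Wu, \emph{An elementary method in the study of nonnegative curvature}, Acta Math. 142 (1979), 57--78.

\bibitem[Wu23]{Wu23} Y. Wu, \emph{Free boundary stable minimal hypersurfaces in positively curved 4-manifolds}, arXiv:2308.08103.

\bibitem[Wu25]{Wu25} Y. Wu, \emph{Rigidity of complete free boundary minimal hypersurfaces in convex NNSC manifolds}, arXiv:2504.20585.

\end{thebibliography}

\end{document}
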